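\documentclass[a4paper,10pt]{article}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,cite}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\eremk}{\hbox{}\hfill\rule{0.8ex}{0.8ex}}
\newcommand{\R}{\mathbb R}
\newcommand{\Op}{\Omega^+}
\newcommand{\n}{\mathbf n}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Qc}{\mathcal Q}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{\textbf{\large Impedance coupling and sound-hard scattering\\ by arbitrary convex obstacles}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove the nontrapping resolvent estimate for the Helmholtz equation outside every sound-hard convex obstacle in two and three dimensions.
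No smoothness is assumed, so all convex polyhedra are covered, and the constant is independent of the shape.
The estimate also holds for mixed and impedance boundary conditions.
In three dimensions it yields exponential decay of the local energy.
The proof couples the solution, through impedance traces, to a chain of auxiliary fields.
This shows that the real part of the exterior Dirichlet-to-Neumann operator of a convex body has a sign at every wavenumber.
A sharp coercivity estimate for that operator follows.
\end{abstract}

\section{Introduction}
We study acoustic scattering by a bounded convex domain $\Omega\subset\R^d$, $d\in\{2,3\}$, with boundary $\Gamma$ and exterior $\Op:=\R^d\setminus\overline\Omega$.
For a sound-hard obstacle, the time-harmonic field is the outgoing solution of
\begin{equation}\label{eq:neumann}
-\Delta w-k^2w=f\quad\text{in }\Op,\qquad \partial_\n w=0\quad\text{on }\Gamma,
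\end{equation}
where $k\ge k_0>0$ and $f$ is supported in $\Op_R:=\{x\in\Op:|x|<R\}$.
A convex body traps no rays. One therefore expects the \emph{nontrapping estimate}
\begin{equation}\label{eq:nontrapping}
\|\nabla w\|_{L^2(\Op_R)}+k\|w\|_{L^2(\Op_R)}\le C\|f\|_{L^2(\Op_R)},\qquad C\text{ independent of }k.
\end{equation}
This bound governs the decay of waves in the time domain.
Bounds of this type are also the input of the wavenumber-explicit analysis of finite and boundary element methods; see \cite{CGLS,MelenkSauter,MPR}.

For sound-soft obstacles, the multiplier method of Morawetz \cite{Morawetz61,LMP} gives \eqref{eq:nontrapping} for all star-shaped domains, whatever their regularity \cite{CM}.
For sound-hard obstacles, the same multiplier produces the boundary term $(x\cdot\n)(k^2|w|^2-|\nabla_\Gamma w|^2)$, which has no sign, and the available results are more restrictive.
Estimate \eqref{eq:nontrapping} is classical for $C^\infty$ nontrapping obstacles \cite{Morawetz75,MRS,Vainberg,MelroseSjostrand,Ralston}.
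Baskin and Wunsch \cite{BW} proved it for nontrapping polygons in the plane.
The same gap appears for boundary operators: the bounds in \cite{Spence,BSW} for the Dirichlet-to-Neumann (DtN) operator cover star-shaped Lipschitz obstacles, whereas those for its inverse do not.
For general obstacles, polynomial bounds hold outside a set of wavenumbers of small measure \cite{LSW}.
For general convex polyhedra in $\R^3$, or for convex bodies of class $C^1$, we are not aware of any polynomial bound for \eqref{eq:neumann} that is valid for all $k\ge k_0$.

We prove \eqref{eq:nontrapping} for every convex obstacle, with a constant that does not depend on its shape (Theorem~\ref{thm:main}).
The key point is a sign property. Let $\Lambda_k$ map the Dirichlet trace of an outgoing solution $u$ to $-\partial_\n u$, where $\n$ points out of $\Omega$. We show that
\begin{equation}\label{eq:sign-intro}
\Re\langle\Lambda_k\varphi,\varphi\rangle\ge0\qquad\text{for all convex $\Omega$, all $k>0$, and all $\varphi\in H^{1/2}(\Gamma)$.}
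\end{equation}
For balls, \eqref{eq:sign-intro} follows by separation of variables \cite{Nedelec,CM,MelenkSauter}.
For planar screens, the Fourier transform gives an analogous sign and leads to coercivity estimates \cite{HaDuong,CH}.
For sufficiently smooth, uniformly convex obstacles and large $k$, coercivity of a combined field operator is proved in \cite{SKS}.
To our knowledge, \eqref{eq:sign-intro} is new for general convex bodies, even smooth ones.

We also obtain $\|\Lambda_k^{-1}\|_{L^2(\Gamma)\leftarrow L^2(\Gamma)}\le Ck^{-1/2}$ for all convex obstacles.
The exponent is optimal as soon as $\Gamma$ has a flat part.
The bounds of \cite{BSW} are $Ck^{-1/3}$ for smooth nontrapping obstacles and $Ck^{-2/3}$ for smooth obstacles of strictly positive curvature.
Finally, for $d=3$ we extend the exponential decay theorem of Lax, Morawetz, and Phillips \cite{LMP} to all sound-hard convex obstacles.

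Our construction resembles the mortar coupling of Mascotto, Melenk, Perugia, and Rieder \cite{MMPR}.
There, fields are coupled through the impedance trace $\partial_\n u+iku$, so that each subproblem is solvable for all $k$.
The equations are then added in such a way that the leading coupling terms drop out of the real part.
What remains is a nonnegative form plus a compact perturbation that grows with $k$.
Here, impedance traces link infinitely many fields, on the supporting half-spaces of $\Omega$.
Starting from $u_0=u$, we take a tangential derivative of $u_j$ as the impedance trace of a new field $u_{j+1}$.
After summation over $j$, the coupling terms reduce to a surface divergence plus a sum of squares weighted by the principal curvatures. No compact perturbation is left.

Several ingredients have a history.
Recursively coupled auxiliary fields are used in high order absorbing boundary conditions \cite{HW}.
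For a point source, our fields are classical undistorted spherical waves \cite{Bateman}.
The passage from \eqref{eq:sign-intro} to \eqref{eq:nontrapping} quantifies the principle behind Foster's reactance theorem \cite{Foster}: a sharp resonance forces a change of sign.
That step also uses the sound-soft estimate of \cite{CM} and a continuation argument of Vodev \cite{Vodev}.

\paragraph*{Notation.}
We write $B_R$ for the ball of radius $R$ about the origin.
After a translation and a scaling, $0\in\Omega\subset B_1$. We fix $R\ge3$ and $k_0>0$.
The norm and inner product of $L^2(D)$ are $\|\cdot\|_{0,D}$ and $(\cdot,\cdot)_{0,D}$.
The pairing $\langle\cdot,\cdot\rangle$ of $H^{-1/2}(\Gamma)$ and $H^{1/2}(\Gamma)$ extends $(\cdot,\cdot)_{0,\Gamma}$ and is antilinear in its second argument.
The traces of $v$ and $\partial_\n v$ from $\Op$ are $\gamma_0v$ and $\gamma_1v$. We set
\[
\|v\|_{1,k,D}^2:=\|\nabla v\|^2_{0,D}+(1+k^2)\|v\|^2_{0,D},\qquad
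\|\varphi\|_{\frac12,k,\Gamma}:=\inf\{\|v\|_{1,k,\Op}:\gamma_0v=\varphi\}.
\]
We fix a real cut-off function $\chi\in C_0^\infty(B_2)$ with $\chi=1$ on $B_{3/2}$, and write $[\Delta,\chi]v=2\nabla\chi\cdot\nabla v+v\Delta\chi$.
Unless stated otherwise, the constants hidden in $\lesssim$ depend only on $R$ and $k_0$. In particular, they do not depend on $\Omega$.

\paragraph*{Outline of the paper.}
Section~\ref{sec:problem} states the main result and the known facts that we use.
Section~\ref{sec:sign} introduces the auxiliary fields and proves \eqref{eq:sign-intro}.
Section~\ref{sec:explicit} contains the wavenumber-explicit estimates, and Section~\ref{sec:decay} their consequences for the wave equation.
We conclude in Section~\ref{sec:conclusions}. The appendix contains the continuation argument.

\section{The scattering problem and the main result}\label{sec:problem}
Let
\[
G_z(x)=\frac{e^{iz|x|}}{4\pi|x|}\quad(d=3),\qquad G_z(x)=\frac i4H_0^{(1)}(z|x|)\quad(d=2),
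\]
and let $\Nc_zh:=G_z*h$ be the Newton potential.
We call a function \emph{$z$-outgoing} if it belongs to $H^1(\Op_\rho)$ for all $\rho$ and coincides, outside some ball, with $\Nc_zh$ for a compactly supported $h\in L^2(\R^d)$.
For solutions of the Helmholtz equation with compactly supported source, this is the Sommerfeld condition if $z>0$, and it means membership in $H^1(\Op)$ if $\Im z>0$.

We treat several boundary conditions at once. Let
\[
\Qc:=\{a\in\mathbb C:\ \Re a\ge0,\ \Im a\le0\}.
\]
Let $X$ be a closed subspace of $H^{1/2}(\Gamma)$, and let $\beta\in L^\infty(\Gamma)$ take values in $\Qc$.
Given $f\in L^2(\Op_R)$, extended by zero, and $g\in L^2(\Gamma)$, we consider the problem
\begin{equation}\label{eq:problem}
\begin{cases}
\text{find a $k$-outgoing $w$ with $\gamma_0w\in X$ such that}\\
-\Delta w-k^2w=f\quad\text{in }\Op,\\
\langle-\gamma_1w+\beta\gamma_0w,\psi\rangle=\langle g,\psi\rangle\quad\forall\psi\in X.
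\end{cases}
\end{equation}
The choice $X=H^{1/2}(\Gamma)$, $\beta=0$, $g=0$ gives \eqref{eq:neumann}, and $X=\{0\}$ gives the sound-soft problem.
If $X$ consists of the functions vanishing on a measurable subset of $\Gamma$, we obtain mixed conditions.
Impedance conditions correspond to $\beta=-ik\eta$ with $\eta\ge0$.

\begin{thm}\label{thm:main}
Let $d\in\{2,3\}$, let $\Omega$ be convex, and let $k\ge k_0$. Then \eqref{eq:problem} has a unique solution, and
\begin{equation}\label{eq:main}
\|w\|_{1,k,\Op_R}+k^{3/4}\|\gamma_0w\|_{0,\Gamma}\le C\bigl(\|f\|_{0,\Op_R}+k^{1/4}\|g\|_{0,\Gamma}\bigr).
\end{equation}
The constant $C$ depends only on $R$ and $k_0$. It is independent of $k$, $\Omega$, $X$, and $\beta$.
\end{thm}
The proof is given in Section~\ref{sec:proof-main}.

\subsection{Known facts on exterior problems}
A bounded convex domain is Lipschitz, so the standard theory applies \cite{McLean,CGLS}.
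Let $z\neq0$ with $\Re z\ge0$ and $\Im z\ge0$.
Each $\varphi\in H^{1/2}(\Gamma)$ is the trace of a unique $z$-outgoing solution $u$ of $\Delta u+z^2u=0$ in $\Op$.
The operator $\Lambda_z\varphi:=-\gamma_1u$ is bounded from $H^{1/2}(\Gamma)$ to $H^{-1/2}(\Gamma)$ and depends continuously on $z$.
For $\Im z>0$, Green's formula gives
\begin{equation}\label{eq:green}
\langle\Lambda_z\varphi,\varphi\rangle=a_z(u,u),\qquad a_z(u,v):=(\nabla u,\nabla v)_{0,\Op}-z^2(u,v)_{0,\Op}.
\end{equation}
The form $a_z$ is then coercive, since
\begin{equation}\label{eq:az}
-\Im\bigl(\bar z\,a_z(v,v)\bigr)=\Im z\,\bigl(\|\nabla v\|_{0,\Op}^2+|z|^2\|v\|_{0,\Op}^2\bigr).
\end{equation}
By \eqref{eq:green} and continuity,
\begin{equation}\label{eq:im}
\Im\langle\Lambda_z\varphi,\varphi\rangle\le0\qquad\text{for }\Re z\ge0,\ \Im z\ge0,\ z\ne0.
\end{equation}

We use two wavenumber-explicit results.
The first is due to Chandler-Wilde and Monk \cite[Sec.~3]{CM}.
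If $\Omega\subset B_1$ is star-shaped with respect to the origin, the solution $\Sc_D(k)f$ of \eqref{eq:problem} with $X=\{0\}$ satisfies
\begin{equation}\label{eq:dirichlet}
\|\Sc_D(k)f\|_{1,k,\Op_R}\lesssim\|f\|_{0,\Op_R}\qquad\forall k\ge k_0,
\end{equation}
with a constant independent of $\Omega$.

The second is the bound for the free resolvent; see \cite{Vainberg} and, for $d=3$, \cite[Thm.~3.1]{DZ}.
Let $\delta_0:=\min\{1,k_0/2\}$ and $k\ge k_0$.
The map $z\mapsto\Nc_z$ is holomorphic on $|z-k|<\delta_0$ as an operator from $L^2(B_R)$ to $H^1(B_R)$, and on this disc
\begin{equation}\label{eq:free}
\|\Nc_zh\|_{1,k,B_R}\lesssim\|h\|_{0,B_R}.
\end{equation}
For $d=3$, the same holds with $k=0$.

\section{Impedance coupling and the sign of the DtN operator}\label{sec:sign}
This section is devoted to the following result, which contains \eqref{eq:sign-intro}.

\begin{thm}[Sign of the DtN operator]\label{thm:sign}
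Let $\Omega\subset\R^d$, $d\in\{2,3\}$, be any bounded convex domain. Let $z\ne0$ with $\Re z\ge0$ and $\Im z\ge0$. Then
\begin{equation}\label{eq:sign}
\Re\langle\Lambda_z\varphi,\varphi\rangle\ge\Im z\,\|\varphi\|^2_{0,\Gamma}\qquad\forall\varphi\in H^{1/2}(\Gamma).
\end{equation}
In particular, by \eqref{eq:im}, $\langle\Lambda_z\varphi,\varphi\rangle\in\Qc$.
\end{thm}

\subsection{The auxiliary fields}
In this subsection $d=3$, and $u$ is a finite sum of point sources,
\begin{equation}\label{eq:sources}
u(x)=\sum_{\ell=1}^Nc_\ell\,G_z(x-y_\ell),\qquad c_\ell\in\mathbb C,\quad y_\ell\in\Omega.
\end{equation}
We work on the open set
\[
\mathcal U:=\{(x,\nu)\in\R^3\times\mathbb S^2:\ (x-y_\ell)\cdot\nu>0\text{ for all }\ell\}.
\]
By convexity, $\mathcal U$ contains $(x,\nu)$ whenever $\nu$ is the outer normal of a supporting plane of $\Omega$ at $x\in\Gamma$.

Given $\nu$, choose a positively oriented orthonormal frame $(e_1,e_2,e_3)$ with $e_3=\nu$.
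Set $\partial_p:=e_p\cdot\nabla$ and $\partial_\pm:=\partial_1\pm i\partial_2$. These derivatives act on $x$ with the frame held fixed.
For $\xi\in\R^3$ with components $\xi_p=\xi\cdot e_p$, length $r$, and $\xi_3>0$, let
\[
\zeta(\xi):=\frac{\xi_1+i\xi_2}{r+\xi_3},\qquad\text{so that}\quad|\zeta(\xi)|^2=\frac{r-\xi_3}{r+\xi_3}<1.
\]
We define
\begin{equation}\label{eq:uj}
u_j(x):=\sum_{\ell=1}^Nc_\ell\,G_z(x-y_\ell)\,\zeta(x-y_\ell)^j,\qquad j\in\mathbb N_0.
\end{equation}
Thus $u_0=u$. As $j\to\infty$, the functions $u_j$ and their derivatives with respect to $x$ and to the frame decay geometrically, locally uniformly over $\mathcal U$.
This justifies the termwise differentiation of all series below.

\begin{lem}[Impedance coupling]\label{lem:chain}
For all $j\in\mathbb N_0$,
\begin{align}
(\partial_3+iz)u_{j+1}&=\partial_+u_j,\label{eq:chain1}\\
(\partial_3-iz)u_j&=-\partial_-u_{j+1}.\label{eq:chain2}
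\end{align}
\end{lem}
\begin{proof}
It suffices to consider one source. Let $\xi=x-y_\ell$, $\xi_\pm=\xi_1\pm i\xi_2$, and $G=G_z(\xi)$.
We have $\nabla G=\mu G\xi$, where $\mu$ is defined by $iz=\mu r+1/r$. Direct calculation gives
\[
\xi_+=(r+\xi_3)\zeta,\quad \xi_-\zeta=r-\xi_3,\qquad
\partial_3\zeta=-\frac\zeta r,\quad\partial_+\zeta=-\frac{\zeta^2}r,\quad\partial_-\zeta=\frac1r.
\]
Therefore
\begin{align*}
(\partial_3+iz)(G\zeta^{j+1})&=G\zeta^{j+1}\Bigl(\mu(r+\xi_3)-\frac jr\Bigr)=\partial_+(G\zeta^j),\\
(\partial_3-iz)(G\zeta^{j})&=-G\zeta^{j}\Bigl(\mu(r-\xi_3)+\frac{j+1}r\Bigr)=-\partial_-(G\zeta^{j+1}).\qedhere
\end{align*}
\end{proof}

\begin{remark}
The two equations imply that each $u_j$ solves the Helmholtz equation.
For $z=k$, the left-hand side of \eqref{eq:chain1} is the mortar variable $\partial_\nu u_{j+1}+iku_{j+1}$ of \cite{MMPR} on a supporting plane.
So $u_{j+1}$ solves the impedance problem with datum $\partial_+u_j$ in the half-space beyond that plane.
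The symbol $i(k+\sqrt{k^2-|\omega|^2})$ of this boundary condition does not vanish at any tangential frequency $\omega$.
The Neumann symbol, in contrast, vanishes at $|\omega|=k$.
\eremk
\end{remark}

The coupling terms are collected in
\begin{equation}\label{eq:V}
J:=\sum_{j\ge0}\overline{u_j}\,u_{j+1},\qquad V(x,\nu):=\Re\bigl(J\,(e_1-ie_2)\bigr)=(\Re J)\,e_1+(\Im J)\,e_2.
\end{equation}
A rotation of the frame about $\nu$ multiplies $e_1+ie_2$, $\zeta$, and $J$ by the same unimodular number.
Hence $V$ does not depend on the choice of $e_1$, $e_2$.
It is a smooth map $\mathcal U\to\R^3$ with $V(x,\nu)\cdot\nu=0$.
We write $D_\nu V[t]$ for its derivative with respect to $\nu$ in a direction $t\perp\nu$.

\begin{lem}\label{lem:V}
On $\mathcal U$, we have
\begin{equation}\label{eq:telescope}
-\Re\bigl(\bar u\,\partial_3u\bigr)=\Im z\,\Bigl(|u|^2+2\sum_{j\ge1}|u_j|^2\Bigr)+e_1\cdot\partial_1V+e_2\cdot\partial_2V,
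\end{equation}
and
\begin{equation}\label{eq:monotone}
\begin{split}
e_1\cdot D_\nu V[e_1]&=-\frac12\sum_{j\ge0}(j+1)\,|u_j+u_{j+2}|^2,\\
e_2\cdot D_\nu V[e_2]&=-\frac12\sum_{j\ge0}(j+1)\,|u_j-u_{j+2}|^2.
\end{split}
\end{equation}
\end{lem}
\begin{proof}
\emph{Proof of \eqref{eq:telescope}:}
Multiply \eqref{eq:chain1} by $\overline{u_{j+1}}$ and \eqref{eq:chain2} by $\overline{u_j}$, subtract, and take real parts.
Since $\Re(\overline{u_{j+1}}\,\partial_+u_j)=\Re(u_{j+1}\,\partial_-\overline{u_j})$, we get
\[
\Re\bigl(\overline{u_{j+1}}\,\partial_3u_{j+1}\bigr)-\Re\bigl(\overline{u_j}\,\partial_3u_j\bigr)
=\Im z\,\bigl(|u_j|^2+|u_{j+1}|^2\bigr)+\Re\partial_-\bigl(\overline{u_j}\,u_{j+1}\bigr).
\]
We sum over $j\ge0$. The left-hand side telescopes, and $\Re\partial_-J=\partial_1\Re J+\partial_2\Im J$. This gives \eqref{eq:telescope}.

\emph{Proof of \eqref{eq:monotone}:}
Keep $x$ and $e_2$ fixed and rotate the frame:
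\[
e_1(t)=e_1\cos t-e_3\sin t,\qquad e_3(t)=e_3\cos t+e_1\sin t.
\]
A dot denotes the derivative at $t=0$. Then $\dot\nu=e_1$, $\dot\xi_1=-\xi_3$, $\dot\xi_2=0$, and $\dot\xi_3=\xi_1$. Hence
\[
\dot\zeta=-\frac{\xi_3}{r+\xi_3}-\zeta\,\frac{\xi_1}{r+\xi_3}
=-\frac{1-|\zeta|^2}2-\zeta\,\frac{\zeta+\bar\zeta}2=-\frac{1+\zeta^2}2.
\]
It follows that $\dot u_0=0$ and $\dot u_{j+1}=-\frac12(j+1)(u_j+u_{j+2})$ for $j\ge0$. Consequently,
\[
\dot J=\sum_{j\ge0}\Bigl(\overline{\dot u_{j+1}}\,u_{j+2}+\overline{u_j}\,\dot u_{j+1}\Bigr),
\]
and therefore
\[
\Re\dot J=\sum_{j\ge0}\Re\Bigl(\overline{(u_j+u_{j+2})}\,\dot u_{j+1}\Bigr)=-\frac12\sum_{j\ge0}(j+1)|u_j+u_{j+2}|^2.
\]
Since $e_1\cdot\dot e_1=0$ and $\dot e_2=0$, we have $e_1\cdot\dot V=\Re\dot J$. This is the first identity.
The second is the first one in the frame $(e_2,-e_1,e_3)$, in which $u_j$ is replaced by $(-i)^ju_j$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sign}}
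\emph{1.~step (smooth $\Gamma$ and point sources, $d=3$):}
Let $\Gamma$ be $C^\infty$ and let $u$ be given by \eqref{eq:sources}.
Then $W(x):=V(x,\n(x))$ is a smooth tangential vector field on the closed surface $\Gamma$, so that $\int_\Gamma\operatorname{div}_\Gamma W=0$.
At a given point of $\Gamma$, choose $e_1$, $e_2$ to be principal directions.
The derivative of $\n$ along $e_p$ is $\kappa_pe_p$, where $\kappa_p\ge0$ by convexity.
The chain rule gives, at that point,
\[
\operatorname{div}_\Gamma W=\sum_{p=1}^2e_p\cdot\partial_pV+\sum_{p=1}^2\kappa_p\,e_p\cdot D_\nu V[e_p].
\]
We insert Lemma~\ref{lem:V} and integrate over $\Gamma$ to obtain
\begin{equation}\label{eq:identity}
\begin{split}
-\Re\int_\Gamma\bar u\,\partial_\n u
={}&\Im z\int_\Gamma\Bigl(|u|^2+2\sum_{j\ge1}|u_j|^2\Bigr)\\
&+\frac12\int_\Gamma\sum_{j\ge0}(j+1)\Bigl(\kappa_1|u_j+u_{j+2}|^2+\kappa_2|u_j-u_{j+2}|^2\Bigr).
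\end{split}
\end{equation}
The principal frame is used only pointwise and need not be continuous.
All terms on the right are nonnegative, so \eqref{eq:sign} holds for $\varphi=\gamma_0u$.

\emph{2.~step (general $\Gamma$ and point sources, $d=3$):}
There are $C^\infty$ convex domains $\Omega_m\supset\overline\Omega$ that converge to $\Omega$ in the Hausdorff distance \cite[Sec.~3.4]{Schneider}.
Step~1 applies to $u$ on $\Gamma_m:=\partial\Omega_m$.
Since $u$ is smooth in a neighborhood of $\overline{\Op}$,
\[
\Re\int_{\Gamma_m}\bar u\,\partial_\n u-\Re\int_\Gamma\bar u\,\partial_\n u
=\int_{\Omega_m\setminus\overline\Omega}\bigl(|\nabla u|^2-\Re(z^2)|u|^2\bigr)\longrightarrow0.
\]
The nearest point projection $\pi$ onto $\overline\Omega$ has Lipschitz constant $1$ and maps $\Gamma_m$ onto $\Gamma$.
The areas of the $\Gamma_m$ are bounded. Hence
\[
\int_\Gamma|u|^2\le\int_{\Gamma_m}|u\circ\pi|^2=\int_{\Gamma_m}|u|^2+o(1),
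\]
and \eqref{eq:sign} holds on $\Gamma$ for $\varphi=\gamma_0u$.

\emph{3.~step (density, $d=3$):}
Both sides of \eqref{eq:sign} are continuous on $H^{1/2}(\Gamma)$.
It thus suffices to show that the traces of the functions \eqref{eq:sources} are dense.
Suppose that $\lambda\in H^{-1/2}(\Gamma)$ annihilates all of them.
Then the single layer potential of $\bar\lambda$ vanishes in $\Omega$.
Its Dirichlet trace does not jump across $\Gamma$, so it also vanishes in $\Op$, by uniqueness for the exterior Dirichlet problem.
The jump relation for the normal derivative gives $\lambda=0$.

\emph{4.~step ($d=2$):}
By continuity in $z$, we may assume $\Im z>0$.
Let $u\in H^1(\Op)$ be the solution with trace $\varphi$.
Take a real $\theta\in C_0^\infty(-1,1)$ with $\int\theta^2=1$, and set $\theta_L(s):=L^{-1/2}\theta(s/L)$.
In the exterior of the convex domain $\Omega\times(-L,L)\subset\R^3$, define
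\[
U(x):=u(x_1,x_2)\,\theta_L(x_3)\quad\text{if }|x_3|<L,\qquad U(x):=0\quad\text{otherwise.}
\]
The function $U$ is bounded in $H^1$ as $L\to\infty$, and its trace has $L^2$ norm $\|\varphi\|_{0,\Gamma}$.
Moreover, $(\Delta+z^2)U=u\,\theta_L''$ is $O(L^{-2})$ in $L^2$.
By \eqref{eq:az}, the exact solution $U_L$ with the same trace satisfies $U_L-U=O(L^{-2})$ in $H^1$.
The case $d=3$ and \eqref{eq:green} now give
\[
\Im z\,\|\varphi\|^2_{0,\Gamma}\le\Re a_z(U_L,U_L)=\Re a_z(U,U)+O(L^{-2})=\Re a_z(u,u)+O(L^{-2}).
\]
Letting $L\to\infty$ completes the proof.\qed

\begin{remark}
Let $d=3$ and let $\Gamma$ be smooth with positive curvatures.
Keeping the term $j=0$ of the last sum in \eqref{eq:identity} and minimizing over $u_2$ gives
\[
\Re\langle\Lambda_k\varphi,\varphi\rangle\ge\int_\Gamma\frac{2\kappa_1\kappa_2}{\kappa_1+\kappa_2}\,|\varphi|^2\qquad\forall k>0.
\]
On a sphere this is the classical bound \cite[Sec.~2.6]{Nedelec}, with equality for constant $\varphi$.
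\eremk
\end{remark}

\section{Wavenumber-explicit analysis}\label{sec:explicit}

\subsection{Coercivity of the DtN operator}
At a single real wavenumber, Theorem~\ref{thm:sign} gives no lower bound for $|\langle\Lambda_k\varphi,\varphi\rangle|$.
We obtain one by using the theorem on both sides of $k$.
The reason is that a smooth curve confined to a quadrant cannot pass close to the vertex at high speed.

\begin{thm}[Coercivity]\label{thm:coercive}
Let $\Omega$ be convex, $k\ge k_0$, and $\varphi\in H^{1/2}(\Gamma)$.
Let $u$ be the $k$-outgoing solution of $\Delta u+k^2u=0$ in $\Op$ with $\gamma_0u=\varphi$. Then
\begin{equation}\label{eq:coercive}
k^{-1}\|u\|^2_{1,k,\Op_R}+k^{-1/2}\|\varphi\|^2_{\frac12,k,\Gamma}+k^{1/2}\|\varphi\|^2_{0,\Gamma}\lesssim|\langle\Lambda_k\varphi,\varphi\rangle|.
\end{equation}
\end{thm}
\begin{proof}
We may assume $\varphi\ne0$. Set $M:=k\|u\|^2_{0,\Op_R}$.

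\emph{1.~step (continuation in the wavenumber):}
By \eqref{eq:dirichlet} and Lemma~\ref{lem:continuation}, there is $\delta\in(0,\delta_0]$, depending only on $R$ and $k_0$, such that $\Sc_D$ extends holomorphically to $|z-k|<\delta$ with a bound of the form \eqref{eq:dirichlet}.
On this disc we set
\[
h_z:=(\Delta+z^2)(\chi u)=(z^2-k^2)\chi u+[\Delta,\chi]u,\qquad u^z:=\chi u+\Sc_D(z)h_z.
\]
Then $u^z$ is a $z$-outgoing solution of $\Delta u^z+z^2u^z=0$ with trace $\varphi$. In particular, $u^k=u$.
The support of $\nabla\chi$ has distance at least $1/2$ from $\partial\Op_R$.
Caccioppoli's inequality therefore gives $\|[\Delta,\chi]u\|_{0,\Op}\lesssim k\|u\|_{0,\Op_R}$, and the same bound holds for $h_z$. Hence
\begin{equation}\label{eq:uz}
\|u^z\|_{0,\Op_R}\lesssim\|u\|_{0,\Op_R}\qquad\text{for }|z-k|<\delta.
\end{equation}

The function
\[
q(z):=-\langle\gamma_1u^z,\varphi\rangle=(\nabla u^z,\nabla(\chi u))_{0,\Op}-z^2(u^z,\chi u)_{0,\Op}
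\]
is holomorphic on the disc, and $q(z)=\langle\Lambda_z\varphi,\varphi\rangle$ if $\Im z\ge0$.
Since $u^z-u$ has zero trace, an integration by parts yields
\[
q(z)-q(k)=-(u^z-u,[\Delta,\chi]u)_{0,\Op}-(z^2-k^2)(u^z,\chi u)_{0,\Op}.
\]
Thus $|q(z)-q(k)|\lesssim M$.
We apply Cauchy's estimates to this bound and to \eqref{eq:uz}.
They provide $C_1$, depending only on $R$ and $k_0$, such that for $|\tau|\le\delta/2$
\begin{equation}\label{eq:taylor}
\begin{split}
|q(k+\tau)-q(k)-\tau q'(k)|&\le C_1M|\tau|^2,\\
\|u^{k+\tau}-u\|_{0,\Op_R}&\le C_1|\tau|\,\|u\|_{0,\Op_R}.
\end{split}
\end{equation}

\emph{2.~step (the volume term):}
Let $\varepsilon:=\min\{\delta/2,1/(6C_1)\}$.
By Theorem~\ref{thm:sign}, both $q(k+\varepsilon)$ and $q(k-\varepsilon)$ lie in $\Qc$. Hence \eqref{eq:taylor} implies
\[
\varepsilon|\Re q'(k)|\le\Re q(k)+C_1M\varepsilon^2,\qquad
\varepsilon|\Im q'(k)|\le-\Im q(k)+C_1M\varepsilon^2.
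\]
Using \eqref{eq:taylor} again, now with $\tau=i\varepsilon$, we find
\[
|q(k+i\varepsilon)|\le3|q(k)|+3C_1M\varepsilon^2\le3|q(k)|+\tfrac12\varepsilon M.
\]
On the other hand, \eqref{eq:green} and the second bound in \eqref{eq:taylor} give
\[
|q(k+i\varepsilon)|\ge-\Im q(k+i\varepsilon)=2k\varepsilon\|u^{k+i\varepsilon}\|^2_{0,\Op}\ge2\left(\tfrac56\right)^2\varepsilon M\ge\varepsilon M.
\]
The last two estimates combine to give
\begin{equation}\label{eq:key}
\varepsilon M\le|q(k+i\varepsilon)|\le6|q(k)|.
\end{equation}

To bound the gradient, take a real $\vartheta\in C_0^\infty(B_{R+1})$ with $\vartheta=1$ on $B_R$, and test the equation with $\vartheta^2u$:
\[
\|\nabla(\vartheta u)\|^2_{0,\Op}=\Re q(k)+k^2\|\vartheta u\|^2_{0,\Op}+\|u\nabla\vartheta\|^2_{0,\Op}.
\]
By \eqref{eq:key} with $R+1$ in place of $R$, the right-hand side is $\lesssim k|q(k)|$.
This bounds the first term in \eqref{eq:coercive}.

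\emph{3.~step (the boundary terms):}
The function $q(z)=\langle\Lambda_z\varphi,\varphi\rangle$ is holomorphic in the open first quadrant, since the form $a_z$ is holomorphic and coercive there.
In this quadrant $\Re q>0$ by \eqref{eq:sign}, and $\Im q<0$ by \eqref{eq:green}.
Hence $iq^2$ takes values in the open right half-plane.

By the Schwarz--Pick lemma, a holomorphic map $P$ of the unit disc into this half-plane satisfies
\[
|P(0)|\le\frac{1+|s|}{1-|s|}\,|P(s)|\qquad\text{for }|s|<1.
\]
We apply this to $iq^2$ on the disc of radius $k$ centered at $k+ik$.
The point $k+i\varepsilon$ corresponds to $|s|=1-\varepsilon/k$. With \eqref{eq:key} we get
\[
|q(k+ik)|\le(2k/\varepsilon)^{1/2}|q(k+i\varepsilon)|\lesssim k^{1/2}|q(k)|.
\]
Let $v\in H^1(\Op)$ be the solution with trace $\varphi$ for $z=k+ik$. By \eqref{eq:green},
\[
q(k+ik)=\|\nabla v\|^2_{0,\Op}-2ik^2\|v\|^2_{0,\Op},
\]
so that $\|\varphi\|^2_{\frac12,k,\Gamma}\lesssim|q(k+ik)|$.
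Finally, \eqref{eq:sign} gives $k\|\varphi\|^2_{0,\Gamma}\le|q(k+ik)|$.
This bounds the other two terms in \eqref{eq:coercive}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proof-main}
Let $v:=\Sc_D(k)f$. A function $w$ solves \eqref{eq:problem} if and only if $w=v+u$, where $u$ is the $k$-outgoing solution of the homogeneous equation whose trace $\varphi\in X$ satisfies
\begin{equation}\label{eq:reduced}
b(\varphi,\psi):=\langle\Lambda_k\varphi,\psi\rangle+(\beta\varphi,\psi)_{0,\Gamma}=\langle g+\gamma_1v,\psi\rangle\qquad\forall\psi\in X.
\end{equation}
Write $Q:=|\langle\Lambda_k\varphi,\varphi\rangle|$. Both summands of $b(\varphi,\varphi)$ lie in $\Qc$, and therefore
\[
\Re\bigl(e^{i\pi/4}b(\varphi,\varphi)\bigr)\ge Q/\sqrt2.
\]
By Theorem~\ref{thm:coercive} and the Lax--Milgram lemma, \eqref{eq:reduced} has a unique solution.

The function $\chi v$ has zero trace and bounded support. Green's formula for $\chi v$ and $u$ thus gives
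\[
-\langle\gamma_1v,\varphi\rangle=((\Delta+k^2)(\chi v),u)_{0,\Op}=(-\chi f+[\Delta,\chi]v,u)_{0,\Op}.
\]
Taking $\psi=\varphi$ in \eqref{eq:reduced} and using \eqref{eq:dirichlet} and \eqref{eq:coercive}, we obtain
\[
Q\lesssim\|f\|_{0,\Op_R}\|u\|_{0,\Op_R}+\|g\|_{0,\Gamma}\|\varphi\|_{0,\Gamma}
\lesssim\bigl(k^{-1/2}\|f\|_{0,\Op_R}+k^{-1/4}\|g\|_{0,\Gamma}\bigr)Q^{1/2}.
\]
Hence
\begin{equation}\label{eq:Q}
(kQ)^{1/2}\lesssim\|f\|_{0,\Op_R}+k^{1/4}\|g\|_{0,\Gamma}.
\end{equation}
By \eqref{eq:coercive}, we have $\|u\|_{1,k,\Op_R}+k^{3/4}\|\varphi\|_{0,\Gamma}\lesssim(kQ)^{1/2}$.
Since $\gamma_0w=\varphi$ and $v$ satisfies \eqref{eq:dirichlet}, estimate \eqref{eq:main} follows.\qed

\subsection{The Neumann-to-Dirichlet operator and sharpness}
The dependence on $k$ in \eqref{eq:nontrapping} cannot be improved for any obstacle, as $w=e^{ikx_1}a(x)$ with $a\in C_0^\infty(\Op_R)$ shows.
The boundary terms in \eqref{eq:coercive} are sharp for every convex polygon and polyhedron.

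\begin{cor}\label{cor:NtD}
For convex $\Omega$ and $k\ge k_0$,
\begin{equation}\label{eq:NtD}
\|\Lambda_k^{-1}\|_{L^2(\Gamma)\leftarrow L^2(\Gamma)}\lesssim k^{-1/2}.
\end{equation}
If $\Gamma$ contains a relatively open flat piece, the reverse inequality holds for $k\ge\max\{1,k_0\}$, with a constant that also depends on $\Omega$.
\end{cor}
\begin{proof}
The upper bound is \eqref{eq:main} with $X=H^{1/2}(\Gamma)$, $\beta=0$, and $f=0$.

For the lower bound, we let constants depend on $\Omega$.
Choose coordinates $(x',x_d)$ centered on the flat piece, such that $\Op$ coincides with $\{x_d>0\}$ in a small ball about their origin.
Let $a$ be a smooth radial function supported in this ball with $a(0)=1$.
Then $w:=e^{ikx_1}a(x',\sqrt k\,x_d)$ solves \eqref{eq:neumann} with $\|f\|_{0,\Op_R}\lesssim k^{3/4}$.
Its trace $\varphi$ has an $L^2(\Gamma)$ norm that is positive and independent of $k$.
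By \eqref{eq:Q}, $|\langle\Lambda_k\varphi,\varphi\rangle|\lesssim k^{1/2}$.

By Theorem~\ref{thm:sign}, the form of $\Lambda_k$ equals $b_1-ib_2$, where $b_1$ and $b_2$ are nonnegative Hermitian forms.
We apply the Cauchy--Schwarz inequality to each of them, with $\psi:=\Lambda_k^{-1}\varphi$:
\[
\|\varphi\|^2_{0,\Gamma}=\langle\Lambda_k\psi,\varphi\rangle
\le2|\langle\Lambda_k\psi,\psi\rangle|^{1/2}|\langle\Lambda_k\varphi,\varphi\rangle|^{1/2}
\lesssim k^{1/4}\,\|\Lambda_k^{-1}\|^{1/2}_{L^2(\Gamma)\leftarrow L^2(\Gamma)}\|\varphi\|_{0,\Gamma}.\qedhere
\]
\end{proof}

\begin{remark}
Let $\mathcal A_k'$ and $\mathcal B_k$ be the combined field operators of \cite[Prop.~3.2]{MMPR}; the second one is the Burton--Miller operator.
The Calder\'on identities give $\mathcal B_k=-\mathcal A_k'\Lambda_k$.
For Lipschitz domains that are star-shaped with respect to a ball, $(\mathcal A_k')^{-1}$ is bounded on $L^2(\Gamma)$ uniformly in $k\ge k_0$; see \cite[Thm.~4.3]{CM} and \cite[Sec.~1]{BSW}.
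Hence \eqref{eq:NtD} yields
\[
\|\mathcal B_k^{-1}\|_{L^2(\Gamma)\leftarrow L^2(\Gamma)}\le C(\Omega,k_0)\,k^{-1/2}
\]
for every convex obstacle.
\eremk
\end{remark}

\begin{remark}
In contrast to \eqref{eq:dirichlet}, the constant in \eqref{eq:nontrapping} is not uniform over star-shaped sound-hard obstacles.
Let $d=2$, and remove the groove $\{r\ge1/2,\ |\theta|\le\varepsilon\}$ from the unit disc.
Fix $k>0$ and $y\ne0$ such that
\[
y''+y'/r+k^2y=0\quad\text{on }(1/2,1),\qquad y'(1/2)=y(1)=0.
\]
Let $w=y(r)$ in the groove and $w=0$ for $r\ge1$.
The functional $a_k(w,\cdot)$ is given by $y'(1)$ times the integral over the mouth of the groove.
By the trace embedding $H^1(B_2\setminus\overline{B_1})\to L^4(\partial B_1)$, its norm on $H^1(\Op)$ is $O(\varepsilon^{3/4})$.
Let $p\in H^1(\Op)$ be its Riesz representative.
Then $w-\chi p$ solves \eqref{eq:neumann} with $f=(1+k^2)\chi p+[\Delta,\chi]p$.
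The $L^2$ norm of $f$ is $O(\varepsilon^{3/4})$, while that of the solution is of order $\varepsilon^{1/2}$.
\eremk
\end{remark}

\section{Resonances and local energy decay}\label{sec:decay}
Let $d=3$ and $\beta=0$. Let $A$ be the self-adjoint operator in $L^2(\Op)$ associated with the form $\|\nabla v\|^2_{0,\Op}$ on $\{v\in H^1(\Op):\gamma_0v\in X\}$.
For $X=H^{1/2}(\Gamma)$, this is the Neumann Laplacian.
The local energy of a function $w(t,x)$ is
\[
E_R(t):=\|\nabla w(t)\|^2_{0,\Op_R}+\|\partial_tw(t)\|^2_{0,\Op_R}.
\]

\begin{thm}\label{thm:decay}
There are $\delta,C>0$, depending only on $R$, such that the following holds for every convex $\Omega\subset\R^3$ with $0\in\Omega\subset B_1$ and every $X$.
\begin{enumerate}[(i)]
\item The operator $\Sc(z)f:=((A-z^2)^{-1}f)|_{\Op_R}$, where $f\in L^2(\Op_R)$ and $\Im z>0$, extends holomorphically to $\Im z>-\delta$. In this half-plane,
\[
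\|\Sc(z)f\|_{1,|z|,\Op_R}\le C\|f\|_{0,\Op_R}.
\]
\item Every finite energy solution of $\partial_t^2w+Aw=0$ whose initial data vanish outside $B_R$ satisfies
\[
E_R(t)\le Ce^{-\delta t}E_R(0)\qquad\forall t\ge0.
\]
\end{enumerate}
\end{thm}
\begin{proof}
\emph{Proof of (i):}
Each ray from the origin meets $\Op$ in a half-line $r>r_0$. If $v$ has bounded support, then along this half-line
\[
\int_{r_0}^\infty|v|^2\,dr=-r_0|v(r_0)|^2-2\Re\int_{r_0}^\infty r\,\bar v\,\partial_rv\,dr.
\]
The boundary term is nonpositive. We thus obtain Hardy's inequality
\begin{equation}\label{eq:hardy}
\bigl\|v/|x|\bigr\|_{0,\Op}\le2\|\nabla v\|_{0,\Op},
\end{equation}
without any boundary condition. By truncation, it holds whenever both sides are finite.

By \eqref{eq:hardy} and the Lax--Milgram lemma, problem \eqref{eq:problem} with $k=0$ and $g=0$ has a solution $v$ with $v/|x|$, $\nabla v\in L^2(\Op)$ and $\|v\|_{1,0,\Op_R}\le C(R)\|f\|_{0,\Op_R}$.
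It is $0$-outgoing: the difference between $(1-\chi)v$ and the Newton potential of $-\Delta((1-\chi)v)$ is harmonic in $\R^3$ and lies in $|x|L^2(\R^3)$, so it vanishes.
Lemma~\ref{lem:continuation} now gives the extension and the bound on a disc $|z|<\delta_1$, where $\delta_1$ depends only on $R$.

Theorem~\ref{thm:main} with $k_0=\delta_1/2$ and Lemma~\ref{lem:continuation} give the same conclusion on discs of a fixed radius about every $k\ge\delta_1/2$.
Negative $k$ are handled by complex conjugation, which replaces $X$ by the space of its conjugates.
For $\Im z>0$, all these families coincide with $\Sc(z)$ by uniqueness. They therefore agree where the discs overlap.
This proves (i) in a strip $|\Im z|<\delta$.
For $\Im z\ge\delta$, the bound follows from \eqref{eq:az}.

\emph{Proof of (ii):}
We use (i) with $R+1$ in place of $R$, and decrease $\delta$ accordingly.
Let $\theta\in C^\infty(\R)$ vanish for $t\le0$ and equal $1$ for $t\ge1$. Then
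\[
(\partial_t^2+A)(\theta w)=h:=2\theta'\partial_tw+\theta''w.
\]
By finite speed of propagation, $h$ is supported in $[0,1]\times\overline{B_{R+1}}$.
Conservation of energy and \eqref{eq:hardy} give $\|h\|^2_{L^2(\R\times\Op)}\le CE_R(0)$.

Let $\widehat h(z):=\int e^{izt}h(t)\,dt$.
For $\Im z>0$, the corresponding transform of $\theta w$ equals $\Sc(z)\widehat h(z)$ on $\Op_{R+1}$.
By (i), the functions $\nabla\Sc(z)\widehat h(z)$ and $z\Sc(z)\widehat h(z)$ belong to the $L^2(\Op_{R+1})$-valued Hardy space $H^2$ of the half-plane $\Im z>-\delta$.
Their squared norms are at most $CE_R(0)$. The Paley--Wiener theorem gives
\[
\int_1^\infty e^{2\delta s}E_{R+1}(s)\,ds\le CE_R(0).
\]
The energy inequality in a backward light cone shows that $E_R(t)\le E_{R+1}(s)$ for $t-1\le s\le t$.
Integration over $s\in[t-1,t]$ proves (ii) for $t\ge2$.
For $t\le2$, it follows from conservation of energy.
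\end{proof}

\section{Conclusions}\label{sec:conclusions}
A chain of fields coupled by impedance traces turns the real part of the exterior DtN form of a convex body into a sum of squares.
Since this holds at every wavenumber, it excludes sharp resonances.
As a result, sound-hard, mixed, and impedance scattering by an arbitrary convex obstacle obey the same estimate as sound-soft scattering, uniformly in the shape.
Edges and vertices need no separate treatment, because only the sign of the curvature enters.
The explicit form \eqref{eq:uj} of the auxiliary fields is specific to the scalar equation in three dimensions, from which the planar case follows.
We make no claim about higher dimensions or about Maxwell's equations.

\appendix
\section{Continuation of the solution operator}
The following lemma is a version of an argument of Vodev \cite{Vodev}.
We include the proof to show that the constants do not depend on the obstacle.

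\begin{lem}\label{lem:continuation}
Let $k\ge k_0$, or let $d=3$ and $k=0$. Fix $X$ and $\beta$, and take $g=0$.
Assume that \eqref{eq:problem} has a solution $\Sc(k)f$, linear in $f\in L^2(\Op_R)$, with
\[
\|\Sc(k)f\|_{1,k,\Op_R}\le C_0\|f\|_{0,\Op_R}.
\]
Then there are $\delta\in(0,\delta_0]$ and $C>0$, depending only on $C_0$, $R$, and $k_0$, with the following property.
For $|z-k|<\delta$, problem \eqref{eq:problem} with $z$ in place of $k$ has a solution $\Sc(z)f$.
The operator $\Sc(z):L^2(\Op_R)\to H^1(\Op_R)$ is holomorphic in $z$, and $\|\Sc(z)f\|_{1,k,\Op_R}\le C\|f\|_{0,\Op_R}$.
\end{lem}
\begin{proof}
In this proof, constants may also depend on $C_0$.
Let $v:=\Sc(k)f$, and extend $(1-\chi)v$ by zero to $\Omega$. Since $v$ is $k$-outgoing,
\[
(1-\chi)v=\Nc_kh,\qquad h:=(1-\chi)f+[\Delta,\chi]v,\qquad\|h\|_{0,B_R}\lesssim\|f\|_{0,\Op_R}.
\]
Set $v_z:=(\Nc_z-\Nc_k)h$. By \eqref{eq:free} and the Schwarz lemma,
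\[
\|v_z\|_{1,k,B_R}\lesssim|z-k|\,\|f\|_{0,\Op_R}\qquad\text{for }|z-k|<\delta_0.
\]
The function $\mathcal P(z)f:=v+(1-\chi)v_z$ equals $v$ near $\Gamma$ and $\Nc_zh$ outside $B_2$.
It thus satisfies the boundary condition and is $z$-outgoing.
From $-(\Delta+z^2)v_z=(z^2-k^2)(1-\chi)v$ we get
\[
-(\Delta+z^2)\mathcal P(z)f=f+\mathcal E(z)f,
\]
where
\[
\mathcal E(z)f:=-(z^2-k^2)\bigl(1-(1-\chi)^2\bigr)v+[\Delta,\chi]v_z.
\]
The function $\mathcal E(z)f$ is supported in $B_2$.
The operator $\mathcal E(z)$ on $L^2(\Op_R)$ is holomorphic in $z$ and has norm $\lesssim|z-k|$.
Choose $\delta$ so that this norm is at most $1/2$ for $|z-k|<\delta$.
Then $\Sc(z):=\mathcal P(z)(I+\mathcal E(z))^{-1}$ has the stated properties.
\end{proof}

\end{document}
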